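\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}

\newcommand{\e}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\ip}[2]{\left\langle #1,#2 \right\rangle}

\title{The Removal Lemma is not Quasi-Polynomial,\\ Even for Graphs of Treewidth Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The graph removal lemma says that a graph which is $\e$-far from being $H$-free contains $H$ with density at least some $\delta_H(\e)>0$. The classical lower bound on $1/\delta_H(\e)$, which comes from Behrend's construction, is quasi-polynomial in $1/\e$. We give a short proof that $1/\delta_H(\e)\ge \exp(\exp(c\sqrt{\log(1/\e)}))$ whenever the core of $H$ contains an induced $K_{2,3}$. In particular, no quasi-polynomial bound holds even among the graphs of treewidth two, the class to which the triangle belongs.
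\end{abstract}

\section{Introduction}

The graph removal lemma, perhaps the best known consequence of Szemer\'edi's regularity lemma, says that a graph with few copies of $H$ can be made $H$-free by deleting few edges. To state it precisely, call an $n$-vertex graph \emph{$\e$-far} from being $H$-free if at least $\e n^2$ of its edges must be deleted in order to destroy all copies of $H$. If $H$ has $k$ vertices, the \emph{density} of $H$ in an $n$-vertex graph is the number of labeled copies of $H$ divided by $n^k$. Let $\delta_H(\e)$ be the infimum of the density of $H$ over all graphs that are $\e$-far from being $H$-free.

\begin{theo}[Removal lemma \cite{RS,EFR}, see \cite{CF}]\label{theo:removal}
For every graph $H$ and every $\e>0$ we have $\delta_H(\e)>0$.
\end{theo}

The regularity lemma bounds $1/\delta_H(\e)$ by a tower of twos whose height is polynomial in $1/\e$. Gowers \cite{Gowers} showed that such towers cannot be removed from the regularity lemma itself. Moshkovitz and Shapira \cite{MS} found a short inductive proof of this fact, and Fox and Lov\'asz \cite{FL} determined the order of the height for one version of the lemma. These results leave open how large the bounds in the \emph{applications} have to be. For Theorem \ref{theo:removal}, Fox \cite{Fox} lowered the height of the tower to $O(\log(1/\e))$; another proof appears in \cite{MS2}.

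In the other direction, Ruzsa and Szemer\'edi \cite{RS} used Behrend's progression-free sets \cite{Behrend} to show that $1/\delta_H(\e)\ge \exp(c\log^2(1/\e))$ when $H$ is a triangle. Alon \cite{Alon} extended this to every non-bipartite $H$, and showed that the dependence is polynomial for bipartite $H$. We know of no published lower bound, for any $H$, that is more than quasi-polynomial. Meanwhile, quasi-polynomial bounds have been established for two of the main consequences of the removal lemma, namely Roth's theorem \cite{KM} and the corners theorem \cite{JLLOS}, and the method behind them has been extended to a counting lemma for arbitrary graphs \cite{FHHK}. One might therefore expect Theorem \ref{theo:removal} to hold with a quasi-polynomial bound, at least when $H$ has a simple structure. We show that this is false. Recall that the \emph{core} of $H$ is a smallest subgraph of $H$ to which $H$ has a homomorphism.

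\begin{theo}\label{theo:main}
There is an absolute constant $c>0$ such that if the core of $H$ contains an induced copy of $K_{2,3}$, then for all sufficiently small $\e>0$,
$$1/\delta_H(\e)\ \ge\ \exp\Big(\exp\big(c\sqrt{\log(1/\e)}\,\big)\Big).$$
\end{theo}

The right-hand side eventually exceeds $\exp(\log^C(1/\e))$ for every fixed $C$. The hypothesis requires neither large chromatic number nor high connectivity, and Lemma \ref{lemma:example} below gives the following explicit instance.

\begin{coro}\label{coro:sp}
There is a graph $H$ of treewidth two (equivalently, with no $K_4$-minor) for which $1/\delta_H(\e)$ is not quasi-polynomial in $1/\e$.
\end{coro}

Such a graph is planar and $2$-degenerate. The treewidth is the smallest possible, since forests are bipartite. Thus, if the triangle removal lemma does have a quasi-polynomial bound, its proof cannot extend to all graphs built by series and parallel compositions. We stress that we obtain no new bound for the triangle or for any other odd cycle, and that the gap between Theorem \ref{theo:main} and Fox's upper bound is still very large.

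Our starting point is the view of Behrend's construction as a protocol for checking an equation $x=u+v$ between $D$-dimensional vectors modulo $M$, which goes back to Chandra, Furst and Lipton \cite{CFL}. The protocol pays for two things (see \cite{LS}). Agreeing on a few squared norms costs a factor polynomial in $DM$, whereas agreeing on the carries costs a factor exponential in $D$. The second payment is unnecessary if the equation is already known to hold approximately. We verify the approximate equation by applying the whole construction, inductively, to the leading digits. For this to work, the inductive step must reveal nothing to the edges that are not meant to see it. We arrange this with two standard devices from cryptography, additive secret sharing and masking by a random integer from a long interval; our induction hypothesis is in the spirit of the zero-knowledge proofs of \cite{IKOS}. The passage from a partite construction to a general $H$ by means of its core follows Alon \cite{Alon}.

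Let us state the induction hypothesis. Write $T=\{a,b,1,2,3\}$ for the vertex set of $K_{2,3}$, and call its six edges $ai$ and $bi$, where $i\in\{1,2,3\}$, the \emph{links}. In a graph with vertex classes indexed by $T$, a \emph{transversal} is a choice of one vertex from each class such that the chosen vertices are adjacent along all six links. Given positive integers $D$ and $B$, put
$$\Omega_1=\Omega_2=\Omega_3=\{-B,\ldots,B\}^D,\qquad \Omega_a=\Omega_b=\Omega_1\times\Omega_2\times\Omega_3 .$$
An \emph{input} is a tuple $z=(z_w)_{w\in T}$ with $z_w\in\Omega_w$. We write $z_a=(g_1,g_2,g_3)$, $z_b=(h_1,h_2,h_3)$ and $z_i=f_i$, and call $z$ \emph{valid} if $f_i=g_i+h_i$ for $i=1,2,3$. A \emph{$(D,B)$-gadget of weight $\rho$} is a graph with vertex classes $\Omega_w\times A_w$ $(w\in T)$, where each $A_w$ is a finite nonempty set of \emph{tags}, whose edges all run along links, and which has the following two properties.
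\begin{itemize}
\item[(G1)] If $(z_w,\tau_w)_{w\in T}$ is a transversal then $z$ is valid.
\item[(G2)] For every valid $z$ there is a measure $\mu_z$ on $\prod_w A_w$, of total mass at least $\rho$, supported on those $\tau$ for which $(z_w,\tau_w)_{w\in T}$ is a transversal, such that for every link $ww'$ each value of $(\tau_w,\tau_{w'})$ receives mass at most $1/(|A_w||A_{w'}|)$.
\end{itemize}
Theorem \ref{theo:main} will follow once we know that the weight need only decay quasi-polynomially with the dimension.

\begin{theo}\label{theo:gadget}
There is a constant $C$ such that for every power of two $D\ge 64$ there is a $(D,D^{40})$-gadget of weight $\exp(-C\log^2 D)$.
\end{theo}

\section{Proof of Theorems \ref{theo:main} and \ref{theo:gadget}}

\subsection{Preliminary lemmas}

We begin with some simple ways of producing gadgets.

\begin{claim}\label{claim:basic}
Let $D$ and $B$ be positive integers.
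\begin{itemize}
\item[(i)] There is a $(D,B)$-gadget of positive weight.
\item[(ii)] If there is a $(D,B)$-gadget of weight $\rho$, then there is a $(D,B')$-gadget of weight $\rho$ for all $B'\le B$.
\item[(iii)] If there is a $(D,(4B)^8)$-gadget of weight $\rho$, then there is an $(8D,B)$-gadget of weight $\rho$.
\end{itemize}
\end{claim}
\begin{proof}
For (i), let each $A_w$ be the set $A$ of valid inputs. Along a link $ww'$, join $(z_w,\tau)$ to $(z_{w'},\tau')$ if $\tau=\tau'$ and the components of $\tau$ at $w$ and $w'$ are $z_w$ and $z_{w'}$. Let $\mu_z$ put mass $|A|^{-2}$ on the point where all five tags equal $z$. For (ii), pass to an induced subgraph.

For (iii), let $\pi:\Z^{8D}\to\Z^D$ replace each block $(c_0,\ldots,c_7)$ of eight consecutive coordinates by $\sum_j c_j(4B)^j$. This map is additive, and it sends vectors bounded by $B$ to vectors bounded by $(4B)^8$. If $f,g,h$ are bounded by $B$, then the entries of $f-g-h$ are smaller than $4B$ in absolute value, so $\pi(f-g-h)=0$ only if $f=g+h$. Hence applying $\pi$ to all vectors of an input does not affect its validity. Keep the same tags, and join two vertices if applying $\pi$ turns them into adjacent vertices of the given gadget.
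\end{proof}

The next lemma turns a gadget into a graph. We use the standard fact that every endomorphism of a core is an automorphism.

\begin{lemma}\label{lemma:graph}
Suppose that $H$ has $k$ vertices and that its core contains an induced $K_{2,3}$. If there is a $(D,D)$-gadget of weight $\rho>0$, then there is a graph $G$ that is $\rho/(6k^4)$-far from being $H$-free and in which $H$ has density at most $k^5D^{-D}$.
\end{lemma}
\begin{proof}
Keep only those vertices of the gadget in which
$$f_1\in\{0,1\}^D,\qquad g_1\in\{0,\ldots,D-1\}^D,\qquad h_1\in\{1-D,\ldots,1\}^D$$
and all other input vectors are zero, and denote the resulting classes by $U_w$. By (G1), at most a $(D+1)^{-D}$ fraction of the tuples in $\prod_{w\in T}U_w$ are transversals. Now choose $f_1$ and $g_1$ uniformly and independently, and set $h_1=f_1-g_1$. This gives a random valid input $z$, and on every link the distribution of $(z_w,z_{w'})$ is at most $(1+1/D)^D<3$ times the uniform one. Weighting the tags by $\mu_z$ and dividing by $3$, we get a measure $\mu$ on transversals, of mass at least $\rho/3$, such that
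\begin{equation}\label{eq:pairs}
\text{each pair in $U_w\times U_{w'}$ receives mass at most } \frac{1}{|U_w||U_{w'}|}
\end{equation}
for every link $ww'$.

Let $K$ be the core of $H$, and identify $T$ with the vertex set of an induced $K_{2,3}$ in $K$. For $w\in V(K)\setminus T$ let $U_w$ be a single new vertex, and join $U_w$ completely to $U_{w'}$ for every edge $ww'$ of $K$ that is not a link. Regard $\mu$ as a measure on $\prod_{w\in V(K)}U_w$. Each new edge $ww'$ has an endpoint outside $T$, so by summing (\ref{eq:pairs}) we see that (\ref{eq:pairs}) holds for these edges too. Let $m$ be a large common multiple of the numbers $|U_w|$, and obtain $G$ by replacing each vertex of $U_w$ with $m/|U_w|$ clones. Then $G$ has $n=|V(K)|m\le km$ vertices.

Fix a homomorphism $\varphi:H\to K$. Take a tuple $(x_w)$ according to $\mu$, and send each vertex $v$ of $H$, independently, to a uniformly random clone of $x_{\varphi(v)}$. This defines a measure on homomorphisms from $H$ to $G$, and if $m$ is large then the injective ones have mass at least $\rho/6$. By (\ref{eq:pairs}), the maps that send a given edge of $H$ onto a given edge of $G$ have mass at most $1/m^2$. Deleting one edge of $G$ therefore destroys mass at most $k^2/m^2$, so making $G$ $H$-free takes at least $\rho m^2/(6k^2)\ge\rho n^2/(6k^4)$ deletions.

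Finally, every copy of $H$ in $G$ contains a copy of $K$. Sending each vertex of this copy to the index of its class is an endomorphism of $K$, and hence an automorphism. So some five vertices of the copy of $H$ are clones of the vertices of a transversal. It follows that $G$ has at most $k^5\cdot D^{-D}m^5\cdot n^{k-5}$ labeled copies of $H$.
\end{proof}

Corollary \ref{coro:sp} is immediate from Theorem \ref{theo:main} and the following example.

\begin{lemma}\label{lemma:example}
There is a graph of treewidth two whose core contains an induced $K_{2,3}$.
\end{lemma}
\begin{proof}
For $d\in\{2,4,6,8,10\}$, form the \emph{necklace} $N(d)$ by taking three vertices, called \emph{junctions}, and connecting each two of them by one path of length $d$ and one of length $23-d$, all six paths being internally disjoint. Call the three resulting $23$-cycles \emph{beads}. Every other cycle of $N(d)$ has length $3d$, $23+d$, $46-d$ or $69-3d$, so it is either even or longer than $23$. Assign the five values of $d$ bijectively to the vertices $w\in T$, and obtain $H$ from $K_{2,3}$ by identifying each $w$ with a junction of a new copy of $N(d_w)$. The blocks of $H$ are series-parallel, so $H$ has treewidth two.

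Let $\varphi$ be an endomorphism of $H$. The beads are the only odd cycles of length at most $23$ in $H$, so $\varphi$ maps each bead isomorphically onto a bead. Consider the images of the three junctions of $N(d_w)$. Every two of them lie on a common bead, at distance $d_w$ along it. They cannot all lie on one bead, since $3d_w\not\equiv0\pmod{23}$. Hence each of them lies on two of three distinct beads, so they are the three junctions of a single necklace, which must be $N(d_w)$. In particular $\varphi(w)$ belongs to $N(d_w)$. For a link $ww'$, the only edge between $N(d_w)$ and $N(d_{w'})$ is $ww'$ itself. Therefore every endomorphism of $H$ fixes $T$ pointwise, and the core of $H$ contains the induced $K_{2,3}$ on $T$.
\end{proof}

\subsection{The construction}\label{subsec:construction}

Fix $D\ge128$ and set
$$B=D^{40},\qquad Q=100D^2,\qquad M=QB .$$
Let $\Gamma'$ be a $(4D,D^4)$-gadget with tag sets $A'_w$. From it we build a graph $\Gamma$, which will turn out to be a $(D,B)$-gadget. For $p\in\Z_M^D$ let $[p]$ be its representative in $\{0,\ldots,M-1\}^D$, and let $\bar p=\lfloor [p]/B\rfloor\in\{0,\ldots,Q-1\}^D$ be its vector of leading digits. Call $p$ \emph{central} if all coordinates of $[p]$ lie between $2DB$ and $M-1-2DB$. Indices in $\{1,2,3\}$ are read modulo $3$.

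A tag in $\Gamma$ consists of \emph{shares}, \emph{masks} (in the classes $a$ and $b$ only), a \emph{label}, and a tag of $\Gamma'$ from the same class. These components range independently over the sets described below.

\paragraph{Shares.} All shares are vectors in $\Z_M^D$. A vertex of class $a$ holds $u_{12},u_{23},u_{31}$, a vertex of class $b$ holds $v_{12},v_{23},v_{31}$, and a vertex of class $i$ holds $x_{i,i+1}$, $y_{i+1,i}$ and $y_{i+2,i}$. Using its own input, each vertex also computes the appropriate ones among
$$u_{i,i+2}=g_i-u_{i,i+1},\qquad v_{i,i+2}=h_i-v_{i,i+1},\qquad x_{i,i+2}=f_i-x_{i,i+1},$$
again in $\Z_M^D$. Our aim is to enforce, for each of the six ordered pairs $i\ne j$, the two equations
\begin{equation}\label{eq:twelve}
x_{ij}=u_{ij}+v_{ij},\qquad y_{ij}=u_{ij}+(-v_{ij}).
\end{equation}
Note that $x_{ij}$ is known to class $i$ and $y_{ij}$ to class $j$. Thus the equation $f_i=g_i+h_i$ has been split into two halves, one for each $4$-cycle through $i$, and a class $j\neq i$ takes part in only one of the halves.

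\paragraph{Masks.} Each of the twelve equations $\sigma$ in (\ref{eq:twelve}) has the form $r=p+q$, where $p$ is known to class $a$, $q$ to class $b$, and $r$ to one of the classes $1,2,3$. Each of these three classes appears in four equations. For every $\sigma$, a vertex of class $a$ holds $s_\sigma,s'_\sigma\in\{0,\ldots,D-1\}^D$, and a vertex of class $b$ holds $t_\sigma,t'_\sigma\in\{0,\ldots,D\}^D$. Define the integer vectors
\begin{equation}\label{eq:shadow}
g^\sigma=\bar p-s_\sigma+Qs'_\sigma,\qquad h^\sigma=\bar q+t_\sigma-Qt'_\sigma,\qquad f^\sigma=\bar r .
\end{equation}
Their entries are at most $QD\le D^4$ in absolute value. Concatenating them over the four equations of class $i$ gives vectors $g'_i,h'_i,f'_i$ of dimension $4D$, which together form an input for $\Gamma'$. In this way each vertex of $\Gamma$ determines, with the help of its $\Gamma'$-tag, a vertex in the same class of $\Gamma'$. We call this vertex its \emph{shadow}.

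\paragraph{Labels.} Fix $i\ne j$ and write $u,v,x,y$ for $u_{ij},v_{ij},x_{ij},y_{ij}$. Two vertices in the classes of a link on the $4$-cycle $a,i,b,j$ can compute the following integer vector and integer:
$$
\begin{array}{lll}
\text{on } ai: & X_a=[u]+[x-u], & \lambda^1_{ij}=\norm{X_a}^2-2\ip{X_a}{[u]}+2\norm{[u]}^2,\\[3pt]
\text{on } bi: & X_b=[x-v]+[v], & \lambda^2_{ij}=2\norm{[v]}^2-2\ip{X_b}{[v]},\\[3pt]
\text{on } aj: & Y_a=[u]-[u-y], & \lambda^3_{ij}=\norm{Y_a}^2-2\ip{Y_a}{[u]},\\[3pt]
\text{on } bj: & Y_b=[y+v]-[v], & \lambda^4_{ij}=2\ip{Y_b}{[v]}.
\end{array}
$$
Here $\norm{\cdot}$ is the Euclidean norm. These $24$ numbers are at most $10DM^2$ in absolute value. A label is a list $(\ell^1_{ij},\ldots,\ell^4_{ij})_{i\neq j}$ of $24$ integers in this range such that $\ell^1_{ij}+\cdots+\ell^4_{ij}=0$ for all $i\ne j$. As $M\le D^{43}$, the set $\Lambda$ of labels satisfies
\begin{equation}\label{eq:labels}
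|\Lambda|\le(21DM^2)^{24}\le D^{2112}.
\end{equation}

\paragraph{Edges.} Two vertices whose classes form a link are adjacent in $\Gamma$ if all of the following hold.
\begin{itemize}
\item[(E1)] Their shadows are adjacent in $\Gamma'$.
\item[(E2)] The six vectors $u_{ij}$ (or $v_{ij}$) of the endpoint in class $a$ (or $b$) are central.
\item[(E3)] They hold the same label, and each number $\lambda^\nu_{ij}$ computed on this link equals the entry $\ell^\nu_{ij}$ of that label.
\end{itemize}

We record the convexity identity on which the construction rests. Suppose that $u$ and $v$ are central, and that $x=u+v+\xi$ and $y=u-v+\eta$ in $\Z_M^D$, where $\xi,\eta$ are integer vectors with entries at most $2DB$ in absolute value. Adding $\pm\xi$ or $\pm\eta$ to $[u]$ or $[v]$ then causes no wrap-around, so $X_a=X_b=[u]+[v]+\xi$ and $Y_a=Y_b=[u]-[v]+\eta$. Call these two vectors $X$ and $Y$. By the parallelogram law,
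\begin{equation}\label{eq:identity}
\lambda^1_{ij}+\lambda^2_{ij}+\lambda^3_{ij}+\lambda^4_{ij}
=\norm{X-[u]-[v]}^2+\norm{Y-[u]+[v]}^2=\norm{\xi}^2+\norm{\eta}^2 .
\end{equation}

\subsection{Proof of correctness}

Everything comes down to the next lemma, where $D$, $B$, $\Gamma'$ and $\Gamma$ are as in Subsection \ref{subsec:construction}.

\begin{lemma}\label{lemma:main}
If $\Gamma'$ has weight $\rho$, then $\Gamma$ is a $(D,B)$-gadget of weight $\rho D^{-5000}$.
\end{lemma}

Before proving it, let us see how it implies the two theorems.

\begin{proof}[Proof of Theorem \ref{theo:gadget}]
By Claim \ref{claim:basic}(i) there is a $(64,64^{40})$-gadget of some weight $\rho_0>0$. Let $D\ge128$ be a power of two, and suppose there is a $(D/2,(D/2)^{40})$-gadget of weight $\rho$. Since $(4D^4)^8\le(D/2)^{40}$, parts (ii) and (iii) of the claim give a $(4D,D^4)$-gadget of weight $\rho$. Lemma \ref{lemma:main} then gives a $(D,D^{40})$-gadget of weight $\rho D^{-5000}$. By induction, for $D=2^m$ we obtain weight $\rho_0\prod_{j=7}^{m}2^{-5000j}\ge\rho_0 2^{-5000m^2}$.
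\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $k=|V(H)|$, and let $D$ be the largest power of two satisfying $\exp(-C\log^2D)\ge 6k^4\e$. For small enough $\e$ we have $D\ge64$ and $D\ge\exp(c\sqrt{\log(1/\e)})$, where $c>0$ is absolute. By Theorem \ref{theo:gadget}, Claim \ref{claim:basic}(ii) and Lemma \ref{lemma:graph}, some graph that is $\e$-far from being $H$-free contains $H$ with density at most $k^5D^{-D}$. This is less than $\exp(-D)$ when $\e$ is small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:main}]
We first verify (G1). Take a transversal of $\Gamma$. By (E1) its shadows form a transversal of $\Gamma'$, so $f^\sigma=g^\sigma+h^\sigma$ for each of the twelve equations $\sigma$. By (\ref{eq:shadow}), this implies
$$\bar r\equiv\bar p+\bar q+t_\sigma-s_\sigma\pmod Q .$$
Multiply by $B$, and recall that each of $[p],[q],[r]$ exceeds $B$ times its vector of leading digits by a vector with entries in $[0,B)$. We find that $r-p-q$ is congruent modulo $M$ to an integer vector with entries at most $(D+2)B\le2DB$ in absolute value. Together with (E2), this means that (\ref{eq:identity}) applies to every pair $i\ne j$. Since $K_{2,3}$ is connected, (E3) shows that the five vertices hold a common label, and so the left-hand side of (\ref{eq:identity}) is zero. Hence $\xi=0$, that is, $x_{ij}=u_{ij}+v_{ij}$. Summing over the two values of $j$ gives $f_i\equiv g_i+h_i\pmod M$. As $3B<M$, the input is valid.

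We turn to (G2). Fix a valid input $z$, and choose the shares, masks and label at random as follows. Let the six vectors $u_{i,i+1},v_{i,i+1}$ and all the masks $s_\sigma,s'_\sigma$ be independent and uniform. Define the shares of the classes $1,2,3$ by (\ref{eq:twelve}). Since $z$ is valid, the computed vectors $x_{i,i+2}$ satisfy (\ref{eq:twelve}) as well. Thus each equation $\sigma$ is a true equation $r=p+q$, and therefore
$$\bar r=\bar p+\bar q+\kappa_\sigma-Q\kappa'_\sigma ,$$
where $\kappa_\sigma,\kappa'_\sigma\in\{0,1\}^D$ are the carries into and out of the leading digits in the addition of $[p]$ and $[q]$. These carries depend only on the shares. Set
$$t_\sigma=s_\sigma+\kappa_\sigma,\qquad t'_\sigma=s'_\sigma+\kappa'_\sigma .$$
By (\ref{eq:shadow}) we get $f^\sigma=g^\sigma+h^\sigma$, so the resulting input $z'$ for $\Gamma'$ is valid.

Each of the twelve vectors $u_{ij},v_{ij}$ is uniform in $\Z_M^D$, so the probability that one of them is not central is at most $12D\cdot 4DB/M=12/25$. Discard these outcomes. In every remaining outcome, (\ref{eq:identity}) with $\xi=\eta=0$ shows that the numbers $\lambda^\nu_{ij}$ form a label, and we give this label to all five vertices. Finally, weight the $\Gamma'$-tags by the measure that (G2) provides for $\Gamma'$ and $z'$. We obtain a measure $\tilde\mu$ on $\prod_w A_w$ of mass at least $\rho/2$. Conditions (E1)--(E3) hold on every link throughout its support.

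It remains to bound the mass of a pair of tags on a link $ww'$. Let $N$ be the number of possible values of the shares and masks held by the two classes, so that
$$|A_w||A_{w'}|=N|\Lambda|^2|A'_w||A'_{w'}| .$$
We claim that, before any outcomes are discarded, each of these $N$ values has probability at most $e^{24}/N$.

Consider a link $ai$. The shares and masks of class $a$ are uniform. Once they are fixed, the three shares $x_{i,i+1}$, $y_{i+1,i}$, $y_{i+2,i}$ of class $i$ are bijective functions of $v_{i,i+1}$, $v_{i+1,i+2}$, $v_{i+2,i}$ respectively. These are the three independent shares of class $b$, so each value has probability exactly $1/N$.

On a link $bi$, the same argument with $a$ and $b$ interchanged shows that the six shares are independent and uniform. They determine all the other shares, and hence all the carries. Given the shares, the $24$ masks $t_\sigma,t'_\sigma$ are therefore uniform on a set of size $D^{24D}$, out of $(D+1)^{24D}$ possibilities. Since $(1+1/D)^{24D}\le e^{24}$, the claim follows.

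In each outcome, whatever the valid input $z'$ is, a given pair of $\Gamma'$-tags on $ww'$ receives mass at most $1/(|A'_w||A'_{w'}|)$. So under $\tilde\mu$ each value of $(\tau_w,\tau_{w'})$ has mass at most
$$\frac{e^{24}}{N|A'_w||A'_{w'}|}=\frac{e^{24}|\Lambda|^2}{|A_w||A_{w'}|}\;.$$
Thus $\mu_z=\tilde\mu/(e^{24}|\Lambda|^2)$ satisfies the bound required in (G2). By (\ref{eq:labels}) its total mass is at least $\rho/(2e^{24}D^{4224})\ge\rho D^{-5000}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alon}
N. Alon, Testing subgraphs in large graphs, Random Structures Algorithms 21 (2002), 359--370.

\bibitem{Behrend}
F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, Proc. Nat. Acad. Sci. USA 32 (1946), 331--332.

\bibitem{CFL}
A. K. Chandra, M. L. Furst and R. J. Lipton, Multi-party protocols, Proc. of STOC 1983, 94--99.

\bibitem{CF}
D. Conlon and J. Fox, Graph removal lemmas, In: {\em Surveys in Combinatorics 2013}, Cambridge Univ. Press, 2013, 1--49.

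\bibitem{EFR}
P. Erd\H{o}s, P. Frankl and V. R\"odl, The asymptotic number of graphs not containing a fixed subgraph and a problem for hypergraphs having no exponent, Graphs Combin. 2 (1986), 113--121.

\bibitem{FHHK}
Y. Filmus, H. Hatami, K. Hosseini and E. Kelman, Sparse graph counting and Kelley--Meka bounds for binary systems, Proc. of FOCS 2024.

\bibitem{Fox}
J. Fox, A new proof of the graph removal lemma, Ann. of Math. 174 (2011), 561--579.

\bibitem{FL}
J. Fox and L. M. Lov\'asz, A tight lower bound for Szemer\'edi's regularity lemma, Combinatorica 37 (2017), 911--951.

\bibitem{Gowers}
W. T. Gowers, Lower bounds of tower type for Szemer\'edi's uniformity lemma, GAFA 7 (1997), 322--337.

\bibitem{IKOS}
Y. Ishai, E. Kushilevitz, R. Ostrovsky and A. Sahai, Zero-knowledge from secure multiparty computation, Proc. of STOC 2007, 21--30.

\bibitem{JLLOS}
M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni and M. Sawhney, Quasipolynomial bounds for the corners theorem, arXiv:2504.07006.

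\bibitem{KM}
Z. Kelley and R. Meka, Strong bounds for 3-progressions, Proc. of FOCS 2023.

\bibitem{LS}
N. Linial and A. Shraibman, Larger corner-free sets from better NOF exactly-$N$ protocols, Discrete Analysis 2021:19.

\bibitem{MS}
G. Moshkovitz and A. Shapira, A short proof of Gowers' lower bound for the regularity lemma, Combinatorica 36 (2016), 187--194.

\bibitem{MS2}
G. Moshkovitz and A. Shapira, A sparse regular approximation lemma, Trans. Amer. Math. Soc. 371 (2019), 6779--6814.

\bibitem{RS}
I. Z. Ruzsa and E. Szemer\'edi, Triple systems with no six points carrying three triangles, In: {\em Combinatorics (Keszthely, 1976)}, Colloq. Math. Soc. J\'anos Bolyai 18, 1978, 939--945.

\end{thebibliography}
\end{document}
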